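\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth compactly supported time-periodic solutions\\ for the compressible 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the 2D isentropic Euler equations, with any pressure law, have smooth nonstationary time-periodic solutions that coincide with a gas at rest outside a disk. These solutions rotate uniformly and emit no sound. They can be taken arbitrarily small in every $C^k$ norm or, at low Mach number, locally as close as we wish to any Kirchhoff ellipse.
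\end{abstract}

\tableofcontents

\section{Introduction}

The isentropic motion of an inviscid gas in the plane is governed by the compressible Euler equations
\begin{equation}\label{euler}
\begin{aligned}
\pa_t\rho+\dv(\rho u)&=0,\qquad (x,t)\in\RR^2\times\RR,\\
\pa_t u+u\cdot\nabla u+\nabla h(\rho)&=0,\qquad h(\rho)=\int_1^\rho\frac{p'(s)}{s}\,ds.
\end{aligned}
\end{equation}
The pressure law $p$ is any smooth function with $p'>0$. This includes polytropic and isothermal gases and the shallow water equations. We normalize the state of rest to be $(\rho,u)=(1,0)$.

Can a smooth disturbance of the state of rest stay in a bounded region and oscillate there forever? Our goal is to show that it can. To our knowledge, no such solution of \eqref{euler} was known.

Two mechanisms work against it. The first is the formation of shocks, proved by Lax \cite{Lax} in one dimension, and by Sideris \cite{Si} and Rammaha \cite{Ra} for classes of compactly supported disturbances in three and two dimensions. It takes place for arbitrarily small data and in the presence of vorticity; see Alinhac \cite{Al}, Christodoulou and Miao \cite{CM}, and Luk and Speck \cite{LS}. The global solutions of Serre \cite{Se}, Grassin \cite{Gr}, and Had\v{z}i\'c and Jang \cite{HJ} avoid shocks by expanding into vacuum. Temple and Young \cite{TY} solved the old problem of finding shock-free periodic sound waves. Their waves are one dimensional and periodic in space, and they rely on a nonconstant entropy.

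The second mechanism is radiation. Radial vortices are stationary solutions of \eqref{euler}, but since the work of Lighthill \cite{Li} an unsteady vortex has been regarded as a source of sound. The rotating Kirchhoff ellipse is a textbook example \cite{Howe}. Broadbent and Moore \cite{BM} found that the Kelvin waves of a circular vortex radiate and become unstable in a compressible fluid, and Ford \cite{Fo} found the same for rotating shallow water.

For incompressible fluids much more is known. Uniformly rotating $m$-fold vortex patches, or V-states, were obtained by Burbea \cite{Bu} and by Hmidi, Mateu and Verdera \cite{HMV}. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} found smooth rotating vorticities close to the circular patch, and Radu and Stevenson \cite{RS} desingularized general nondegenerate V-states. Stationary flows with compactly supported velocity which are not locally radial are due to G\'omez-Serrano, Park and Shi \cite{GPS} in the Lipschitz class, to Enciso, Fern\'andez and Ruiz \cite{EFR1} in $C^k$, and to Enciso and Fern\'andez \cite{EF} in $C^\infty$. Rotating ones were constructed in \cite{EFR2}, and quasi-periodic flows were obtained by gluing in \cite{CF,EPT}.

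We take from \cite{CCG} the idea of replacing the boundary of a patch by a thin layer of level sets. The linear problem then stays close to that of the patch. Moreover, the circle on which the fluid turns as fast as the wave lies in an irrotational region, where it causes no singularity. For a gas there are two new difficulties:
\begin{itemize}
\item In the rotating frame the equation is elliptic near the vortex but hyperbolic far from it. Every harmonic of the wave can radiate, so infinitely many amplitudes have to be cancelled.
\item In an incompressible fluid, any compactly supported stationary flow can be pasted into a region in rigid rotation. This fails for a gas, because the rotation stratifies the density.
\end{itemize}
We use the second fact to overcome the first. We surround the vortex by a ring of gas whose angular velocity has a contact of order four with that of the wave on a circle. Because of the stratification, the linearized equation has a repulsive potential of size $d^{-4}$, where $d$ is the distance to that circle. All the harmonics then vanish on it to infinite order, and the flow can be continued outside as a radial one. Boundary potentials of size $d^{-2}$, vorticity functions with two branches, and bifurcation by degree were used for incompressible flows in \cite{EFR1}, which is the closest work to this part of the argument.

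Section \ref{secequations} contains the reformulation of \eqref{euler} and the statements of our two theorems. In section \ref{secchecking} we obtain small solutions by bifurcation, and in section \ref{secvstates} we obtain solutions close to a given V-state. Appendix \ref{appintegrals} verifies a nondegeneracy condition for the classical V-states, and Appendix \ref{appestimates} contains the weighted elliptic estimates.

We will use the following form of Krasnosel'skii's bifurcation theorem. It is the Leray--Schauder index formula combined with the homotopy invariance of the degree; see \cite{De}.

\begin{theorem}[Krasnosel'skii]\label{kras}
Let $X$ be a Banach space, $\mathcal V\subset X$ a ball centered at $0$, and $\mathcal T:[\nu_-,\nu_+]\times\mathcal V\to X$ a continuous compact map. Assume that:
\begin{enumerate}
\item $\mathcal T(\nu,0)=0$ for every $\nu$, and $\pa_\phi\mathcal T$ exists and is continuous.
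\item $1$ is not an eigenvalue of either of the operators $\pa_\phi\mathcal T(\nu_\pm,0)$.
\item The numbers of eigenvalues of these two operators in $(1,\infty)$, counted with algebraic multiplicity, have different parity.
\end{enumerate}
Then for every small $\delta>0$ there is a pair $(\nu,\phi)$ with $\phi=\mathcal T(\nu,\phi)$ and $\|\phi\|_X=\delta$.
\end{theorem}

\section{The equations}\label{secequations}

We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\pa_2,\pa_1)$, and $(r,\theta)$ for polar coordinates. The disk $\{r<R\}$ is denoted by $\DD_R$, and we set $\DD=\DD_1$ and $d=1-r$. An integer $m\geq2$ is fixed. \emph{Symmetric} will mean even in $\theta$ and $\frac{2\pi}{m}$-periodic in $\theta$.

It is convenient to introduce a Mach number $M>0$ and to consider
\begin{equation}\label{eulerM}
\pa_t\rho+\dv(\rho u)=0,\qquad \pa_tu+u\cdot\nabla u+M^{-2}\nabla h(\rho)=0.
\end{equation}
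The speed of sound is given by $c^2=M^{-2}p'(\rho)$. If $(\rho,u)$ solves \eqref{eulerM}, then $(\rho,Mu)(x,Mt)$ solves \eqref{euler}. We look for solutions of \eqref{eulerM} of the form
\begin{equation}\label{rota}
\rho(x,t)=\rho(\mathcal O_{-t}x),\qquad u(x,t)=\mathcal O_t\,u(\mathcal O_{-t}x),
\end{equation}
where $\mathcal O_t$ is the counterclockwise rotation by the angle $t$. In terms of $v=u-x^\perp$, the equations become
$$\dv(\rho v)=0,\qquad \nabla\Big(\frac{|v|^2}2+\frac{h(\rho)}{M^2}-\frac{|x|^2}2\Big)+(\curl v+2)\,v^\perp=0.$$
Setting $\rho v=\nabla^\perp\psi$, we have to find $\psi$, $\rho$, a Bernoulli function $B$ and a potential vorticity $q=\rho^{-1}\curl u$ such that
\begin{gather}
\frac{|\nabla\psi|^2}{2\rho^2}+\frac{h(\rho)}{M^2}=B+\frac{|x|^2}{2},\label{bern}\\
\nabla B=q\nabla\psi,\label{transp}\\
\dv\Big(\frac{\nabla\psi}{\rho}\Big)+2-\rho q=0.\label{vort}
\end{gather}

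If $(x,\nabla\psi,B)$ ranges over a fixed bounded set and $M$ is small, then \eqref{bern} has a unique solution $\rho=\mathcal R(x,\nabla\psi,B)$ close to $1$. The function $\mathcal R$ is smooth, and $c^2>2|v|^2$. Differentiating \eqref{bern} and using \eqref{transp}, we can write \eqref{vort} as $\mathcal P[\psi,B,q]=0$, where
\begin{equation}\label{P}
\mathcal P[\psi,B,q]=\frac1\rho\left(\Delta\psi+\frac{\rho^{-2}\,\nabla^2\psi(\nabla\psi,\nabla\psi)-q|\nabla\psi|^2-x\cdot\nabla\psi}{c^2-\rho^{-2}|\nabla\psi|^2}\right)+2-\rho q
\end{equation}
and $\rho=\mathcal R(x,\nabla\psi,B)$. This operator is uniformly elliptic.

\subsection{The radial flows}

Let $U(r)e_\theta$ be a smooth vector field supported in $\{r\le2\}$. For small $M$ we define $\rho_0$ by
\begin{equation}\label{rho0}
h(\rho_0(r))=-M^2\int_r^\infty\frac{U(s)^2}{s}\,ds,\qquad\text{so that}\qquad \rho_0'=\frac{\rho_0U^2}{rc_0^2}\geq0,
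\end{equation}
where $c_0^2=M^{-2}p'(\rho_0)$. The pair $(\rho_0,Ue_\theta)$ is a stationary solution of \eqref{eulerM} which equals $(1,0)$ for $r\geq2$. Since it is also of the form \eqref{rota}, it gives a solution $(\psi_0,\rho_0,B_0,q_0)$ of \eqref{bern}--\eqref{vort}, with
$$V=U-r,\qquad \psi_0(r)=-\int_r^1\rho_0V\,ds,\qquad q_0=\frac{2+V'+V/r}{\rho_0}.$$

Let $r_1=\frac34$. We fix a function $w\in C^\infty([0,\infty))$ which is positive and nonincreasing on $[0,1)$ and satisfies
$$w=1\ \text{ on }[0,r_1]\cup[2,\infty),\qquad w(r)=(1-r)^4\ \text{ near }r=1.$$
We also fix smooth nonincreasing functions $F$ and $\chi$ with $F=1$ on $(-\infty,-1]$, $F=0$ on $[1,\infty)$, $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. We will use two radial flows. The first is the \emph{empty ring}
\begin{equation}\label{ring}
U(r)=r(1-w(r)).
\end{equation}
The second is the \emph{ring with a core}
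\begin{equation}\label{core}
U(r)=r(1-w(r))+\frac{2\mu\chi(r)}{r}\int_0^rF\Big(\frac{s-\ep}{a\ep}\Big)s\,ds,\qquad \mu=\frac{\nu}{\nu-1},
\end{equation}
where $\nu\in[\nu_-,\nu_+]$ and $\nu_\pm=m\pm\frac12$. The core is a circular patch of radius $\ep$ and vorticity $2\mu$ whose boundary has been replaced by a layer of relative thickness $a$. The value $\nu=m$ corresponds to Kelvin's relation $\frac1{2\mu}=\frac{m-1}{2m}$. We will choose $a$ and $\ep$ small depending only on $m$, and then take $M$ small.

For \eqref{core}, the function $V/r$ is nonincreasing on $(0,r_1]$. It equals $\mu-1+O(a)>0$ for $r\le(1+a)\ep$, and it is negative at $r=\frac14$. Hence $V$ has exactly one zero $r_\nu$ in $(0,1)$. It lies in the interval $((1+a)\ep,\frac14)$, on which $rU$ is constant, $q_0=0$ and $B_0$ is constant.

For both flows, $V=-rd^4$ near $r=1$. By \eqref{rho0},
\begin{equation}\label{barrier}
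\lim_{r\to1^-}d^4\,\frac{q_0'}{V}=-q_0'(1)=\frac{2}{\rho_0(1)c_0(1)^2}>0 .
\end{equation}
This is where compressibility helps: the limit would be zero if the density were constant.

\subsection{The equation for the perturbation}

We now write $B_0$ as a function $\B$ of $\psi_0$ in $\DD$. For the empty ring, $\psi_0$ is decreasing on $[0,1]$ and $B_0$ is constant on $[0,r_1]$. We set $\B=B_0\circ\psi_0^{-1}$ and extend it as a constant to $\psi>\psi_0(0)$.

For the ring with a core, $\psi_0$ increases on $[0,r_\nu]$ and decreases on $[r_\nu,1]$, so $B_0\circ\psi_0^{-1}$ has two branches. Both equal the same constant near the maximum value $\psi_0(r_\nu)$, and we extend them by that constant above it. Near the origin $U=\mu r$. There $\psi_0$ and $B_0$ are smooth functions of $(r^2,\nu)$, given by formulas that remain meaningful for small negative values of $r^2$, and $d\psi_0/d(r^2)=\rho_0(\mu-1)/2>0$. This extends the inner branch smoothly below $\psi_0(0)$. We let $\B$ be the inner branch at points with $r<r_\nu$ and the outer branch at the remaining points.

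In both cases there is $\delta_0>0$ such that $\B$ is defined and smooth on the set
$$\{(x,\psi):\ x\in\DD,\ |\psi-\psi_0(x)|<\delta_0d^5\},$$
and is locally independent of $x$ there. We omit $x$ from the notation. By \eqref{transp},
$$\B(\psi_0)=B_0,\qquad \B'(\psi_0)=q_0,\qquad \rho_0\B''(\psi_0)=q_0'/V.$$
Near $r=1$, $\psi_0$ is $d^5$ times a smooth positive function. Therefore $\B'$ is a smooth function of $\psi^{1/5}$ there, and on the set above
\begin{equation}\label{Bbounds}
|\B'|\le C,\qquad |\B^{(j+1)}|\le C_j\,d^{1-5j}\quad(j\geq1).
\end{equation}
For \eqref{core}, all these objects depend smoothly on $\nu$, and they do not depend on $\nu$ for $r\geq r_1$.

The equation that we will solve in $\DD$ is
\begin{equation}\label{F}
\F[\phi,b,g]\equiv\mathcal P\big[\psi,\ \B(\psi)+b,\ \B'(\psi)+g\big]=0,\qquad\psi=\psi_0+\phi.
\end{equation}
The functions $b$ and $g$ vanish outside $\DD_{1/2}$. They will be used only to place a V-state inside the empty ring.

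Our main result is the following.

\begin{theorem}\label{mainthm}
Let $p$ be smooth with $p'>0$, and let $m\geq2$. There is $\Omega_0>0$ such that for every $\Omega\in(0,\Omega_0)$ the system \eqref{euler} has a solution $(\rho,u)\in C^\infty(\RR^2\times\RR)$, with $\rho>0$, which has the following properties:
\begin{enumerate}
\item $(\rho,u)=(1,0)$ for $|x|\geq2$ and all $t$.
\item It rotates uniformly with angular velocity $\Omega$, and its least period in time is $\frac{2\pi}{m\Omega}$.
\item As $\Omega\to0$, $(\rho-1,u)\to0$ in $C^k(\RR^2\times\RR)$ for every $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $\Sigma$ be a nonempty open subset of $\RR^2$ or $\T^2$, and let $\omega\in(0,\infty)^n$. There is a smooth injective family of states $(\rho_\tau,u_\tau)$, $\tau\in\T^n=(\RR/2\pi\mathbb Z)^n$, equal to $(1,0)$ outside a compact subset of $\Sigma$, such that $t\mapsto(\rho_{\tau+\omega t},u_{\tau+\omega t})$ solves \eqref{euler} for every $\tau$. In particular, there are smooth quasi-periodic solutions with any prescribed frequencies.
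\end{corollary}

\begin{proof}
The system is invariant under $(x,t)\mapsto(\lambda x,\lambda t)$. Take $\lambda$ so large that $\Sigma$ contains $n$ disjoint closed disks of radius $2/\lambda$ and that $\Omega_j=\omega_j/(m\lambda)<\Omega_0$ for every $j$. In the $j$-th disk we place the rescaled solution of Theorem \ref{mainthm} with $\Omega=\Omega_j$, rotated by the angle $\tau_j/m$. The family is injective because the least period of that solution is $2\pi/\omega_j$.
\end{proof}

Our second result gives solutions that are far from radial. Let $N=\frac1{2\pi}\log|\cdot|$. By a \emph{V-state} we mean a pair $(D,\gamma)$, where $\gamma>2$ and $D$ is a smooth, bounded, simply connected, symmetric domain such that
$$\Psi=\gamma N*1_D-\tfrac12|y|^2$$
is constant on $\pa D$. The vorticity $\gamma1_D$ then solves the incompressible Euler equations and rotates with angular velocity $1$. For $\eta\in C(\pa D)$ we define
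$$L\eta=\pa_n\Psi\,\eta+\gamma S\eta,\qquad S\eta(y)=\int_{\pa D}N(y-y')\eta(y')\,d\ell(y'),$$
where $n$ is the outer unit normal and $d\ell$ is arc length. We call the V-state \emph{regular} if $\eta=0$ is the only symmetric solution of
\begin{equation}\label{regular}
L\eta=0,\qquad\int_{\pa D}\eta\,d\ell=\int_{\pa D}|y|^2\eta\,d\ell=0.
\end{equation}
We show in Appendix \ref{appintegrals} that this holds for Burbea's V-states close to the disk, for every $m$, and for all but countably many Kirchhoff ellipses, with $m=2$.

\begin{theorem}\label{vstatethm}
Let $(D,\gamma)$ be a regular V-state or any Kirchhoff ellipse. There is $C>0$ such that for every small $M>0$ the system \eqref{eulerM} has a smooth solution of the form \eqref{rota}, with $\rho>0$ and with $(\rho,u)=(1,0)$ for $|x|\geq C/M$. As $M\to0$, the profile $\rho$ tends locally uniformly to a positive constant, and
$$u\to\gamma\nabla^\perp N*1_D\ \text{ locally uniformly},\qquad \curl u\to\gamma1_D\ \text{ in }L^4_{loc}(\RR^2).$$
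\end{theorem}

\begin{rem}
The disturbances in Theorem \ref{mainthm} stay in a fixed disk, so they are not stationary in any Galilean frame. We make no claim about their stability, nor about compactly supported solutions in $\RR^3$.
\end{rem}

\section{Checking the hypotheses of Krasnosel'skii's theorem and proof of Theorem \ref{mainthm}}\label{secchecking}

Steps 1 to 3 apply to both radial flows. Constants may depend on $M$, except in subsection \ref{subsecindex}.

\subsection{Step 1. The functional setting}

All the spaces below consist of symmetric functions. Let $\varpi=\exp(-d^{-1/2})$. We define Banach spaces $Y\subset L^4(\DD)$ and $X\subset W^{2,4}(\DD)$ by the norms
$$\|f\|_Y=\|\varpi^{-1}f\|_{L^4(\DD)},\qquad \|\phi\|_X=\|d^{-4}\phi\|_Y+\|d^{-2}\nabla\phi\|_Y+\|\nabla^2\phi\|_Y.$$
On the disk of center $x$ and radius $d(x)^2/2$, both $d$ and $\varpi$ are comparable to their values at $x$. The rescaled Sobolev inequality on that disk gives
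\begin{equation}\label{sobolev}
|\phi|\le Cd^3\varpi\|\phi\|_X,\qquad|\nabla\phi|\le Cd\,\varpi\|\phi\|_X.
\end{equation}
The inclusion $X\subset Y$ is compact, by Rellich's theorem and the gain of the factor $d^4$.

\begin{lemma}\label{C1}
$\F$ is a $C^1$ map from a neighborhood of the origin in $X\times L^\infty(\DD_{1/2})\times L^4(\DD_{1/2})$ into $Y$, and $\F[0,0,0]=0$. For the ring with a core, $\F$ and $\pa_\phi\F$ are also jointly continuous in $(\nu,\phi)$.
\end{lemma}

\begin{proof}
Let $Z=\varpi L^\infty(\DD)$, so that $Z\subset Y\cap L^\infty$. By \eqref{sobolev}, $\phi$ and $\nabla\phi$ are bounded in the norm of $Z$ by $C\|\phi\|_X$, and $|\phi|<\delta_0d^5$ if $\|\phi\|_X$ is small. For small $\phi_1,\phi_2\in X$, \eqref{Bbounds} gives $|\B''(\psi_0+\phi_1)|\le Cd^{-4}$ and
$$|\B''(\psi_0+\phi_1)-\B''(\psi_0+\phi_2)|\le Cd^{-9}|\phi_1-\phi_2|\le Cd^{-4}\|\phi_1-\phi_2\|_X.$$
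Multiplication by $d^{-4}$ is bounded from $X$ to $Y$. Hence $\phi\mapsto\B'(\psi)-q_0$ is $C^1$ with values in $Y$. In the same way, $\phi\mapsto\B'(\psi)$ is Lipschitz with values in $L^\infty$, and so $\phi\mapsto\B(\psi)-B_0$ is $C^1$ with values in $Z$.

We can write $\mathcal P=\sum\alpha_{ij}\pa_{ij}\psi+\alpha_1q+\alpha_0$, where each coefficient $\alpha$ is a smooth function of $(x,\nabla\psi,B)$. Let $\alpha^0$ be its value at the radial flow. By Taylor's formula, $\alpha-\alpha^0$ is a $C^1$ function of $(\phi,b)$ in the norm of $Z$. Since $\mathcal P$ vanishes at the radial flow, we have, with $q=\B'(\psi)+g$,
$$\F=\sum\alpha_{ij}\pa_{ij}\phi+\alpha_1(q-q_0)+\sum(\alpha_{ij}-\alpha_{ij}^0)\pa_{ij}\psi_0+(\alpha_1-\alpha_1^0)q_0+(\alpha_0-\alpha_0^0).$$
Each term is the product of a $C^1$ map into $L^\infty$ and a $C^1$ map into $\varpi L^4$. The sum is symmetric because $\F$ commutes with rotations and reflections. Finally, $\nu$ enters smoothly, and only in the region $r\le r_1$.
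\end{proof}

\subsection{Step 2. Smoothness across the unit circle}

Given a small zero $(\phi,b,g)$ of $\F$, we define
\begin{equation}\label{glue}
\rho=\mathcal R(x,\nabla\psi,\B(\psi)+b),\quad u=x^\perp+\frac{\nabla^\perp\psi}\rho\quad\text{in }\DD,\qquad(\rho,u)=(\rho_0,Ue_\theta)\quad\text{outside }\DD.
\end{equation}

\begin{lemma}\label{smooth}
Suppose that near each point of $\DD$ we have $b=\beta(\psi)$ and $g=\beta'(\psi)$ for some smooth function $\beta$. Then $(\rho,u)\in C^\infty(\RR^2)$, and \eqref{rota} solves \eqref{eulerM}. Moreover, if $b=g=0$ and $\|\phi\|_X\to0$, then $(\rho-\rho_0,u-Ue_\theta)\to0$ in every $C^k(\RR^2)$, uniformly in $\nu$.
\end{lemma}

\begin{proof}
Let $B=\B(\psi)+b$ and $q=\B'(\psi)+g$. We have $\psi\in C^{1,1/2}(\overline\DD)$, and $B$ is Lipschitz. Thus the coefficients $\alpha_{ij}$ belong to $C^{1/2}(\overline\DD)$, and elliptic regularity \cite[Theorem 9.19]{GT} gives $\psi\in C^\infty(\DD)$ by bootstrapping. Equations \eqref{bern} and \eqref{transp} hold by construction, and then $\F=0$ is \eqref{vort}.

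It remains to study the solution near $r=1$, where $b=g=0$. By \eqref{Bbounds}, every derivative of $\B$ at $\psi$ is bounded by a power of $1/d$. We differentiate the equation $\sum\alpha_{ij}\pa_{ij}\psi=-\alpha_1q-\alpha_0$ and apply the interior Schauder estimate on disks of radius comparable to $d$. By induction on $k$ this gives $|\nabla^k\phi|\le C_kd^{-n_k}$ for some exponents $n_k$.

On the disk of center $x$ and radius $d/2$, where $d=d(x)$, we have $|\phi|\le C\|\phi\|_X\exp(-(2d)^{-1/2})$ by \eqref{sobolev}. We also have the interpolation inequality
$$\|\nabla^k\phi\|_\infty\le C_k\big(\|\phi\|_\infty^{1/2}\|\nabla^{2k}\phi\|_\infty^{1/2}+d^{-k}\|\phi\|_\infty\big).$$
Therefore
\begin{equation}\label{flat}
|\nabla^k\phi|\le C_{k,j}\,d^j\,\|\phi\|_X^{1/2}\qquad\text{for all }k,j\geq0.
\end{equation}
The same bounds hold for $B-B_0=\phi\int_0^1\B'(\psi_0+s\phi)\,ds$, since the derivatives of the integral grow at most like powers of $1/d$. Hence $\rho-\rho_0$ and $u-Ue_\theta$ vanish to infinite order at $r=1$. So \eqref{glue} is smooth, and it solves the equations on both sides of the circle.

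If $b=g=0$, the argument gives \eqref{flat} in all of $\DD$, with constants independent of $\nu$ and of the small function $\phi$. This proves the last statement.
\end{proof}

\subsection{Step 3. Analysis of the linear part}

\subsubsection{The quadratic form}

Linearizing \eqref{bern} with $B=\B(\psi)$, we find the variation of the density,
$$\dot\rho=\frac{\rho_0q_0\phi-V\phi_r}{c_0^2-V^2}.$$
Linearizing \eqref{vort}, we then obtain
\begin{equation}\label{linear}
\LL\phi\equiv\pa_\phi\F[0,0,0]\phi=\dv\Big(\frac{\nabla\phi-V\dot\rho\,e_r}{\rho_0}\Big)-q_0\dot\rho-\frac{q_0'}V\phi=\dv(A\nabla\phi)-W\phi,
\end{equation}
where
$$A=\frac1{\rho_0}\Big(I+\frac{V^2\,e_r\otimes e_r}{c_0^2-V^2}\Big),\qquad W=\frac{q_0'}V+\frac{\rho_0q_0^2}{c_0^2-V^2}+\dv\Big(\frac{q_0Ve_r}{c_0^2-V^2}\Big).$$
The matrix $A$ is smooth and positive definite on $\overline\DD$. The function $W$ is smooth in $\DD$, and $d^4W$ has a positive limit at $r=1$ by \eqref{barrier}. Thus Lemma \ref{weighted} applies to $\LL$.

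The quadratic form of $-\LL$ is
\begin{equation}\label{form}
\Q(\phi)=\int_\DD\left(\frac{|\nabla\phi|^2}{\rho_0}+\frac{q_0'}V\phi^2+\frac{(\rho_0q_0\phi-V\phi_r)^2}{\rho_0(c_0^2-V^2)}\right)dx.
\end{equation}
Its domain is $\HH=\{\phi\in H^1(\DD):d^{-2}\phi\in L^2\}$. This space embeds compactly in $L^2$, and a cutoff argument shows that smooth compactly supported functions are dense in it. The \emph{index} of $\Q$ is the number of negative eigenvalues of $-\LL$.

The form is diagonal with respect to the modes $\phi=y(r)\cos k\theta$, $k=0,m,2m,\dots$ We denote by $\Q_k(y)$ the corresponding integral with respect to $r\,dr$, and we split it as $\Q_k^{in}+\Q_k^{out}$ according to whether $r<r_1$ or $r>r_1$.

We will repeatedly use the following fact. \emph{If a form is negative definite on a subspace of dimension $j$ and positive definite on a subspace of codimension $j$, then it has index $j$ and trivial kernel.} Indeed, otherwise it would be nonpositive on a subspace of dimension $j+1$, and that subspace would intersect the second one nontrivially.

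\subsubsection{The contribution of the ring}

\begin{lemma}\label{outer}
Let $M$ be so small that $\rho_0\geq\frac23$.
\begin{enumerate}
\item If $k\geq2$, then $\Q_k^{out}(y)\geq-\frac32y(r_1)^2$.
\item If $y(r_1)=0$, then $\Q_0^{out}(y)\geq0$.
\end{enumerate}
Both inequalities are strict unless $y=0$ on $[r_1,1)$. Moreover, there is a fixed $y_*\in C_c^\infty((0,1))$ such that $\Q_0(y_*)<0$ whenever $M$ and, in the case \eqref{core}, $\ep$ are small.
\end{lemma}

\begin{proof}
On $[r_1,1)$ we have $V=-rw$. We use the classical substitution $y=V\xi$, as in \cite{Howard}. A computation gives
$$y'^2=V^2\xi'^2+V'(V\xi^2)',\qquad rq_0'-\Big(\frac{rV'}{\rho_0}\Big)'=-\frac V{r\rho_0}-(2r+V)\frac{\rho_0'}{\rho_0^2}.$$
If $y$ vanishes near $r=1$, an integration by parts yields
$$\int_{r_1}^1\Big(\frac{y'^2}{\rho_0}+\frac{q_0'}Vy^2\Big)r\,dr=\int_{r_1}^1\Big(\frac{V^2}{\rho_0}\Big(r\xi'^2-\frac{\xi^2}r\Big)-V(2r+V)\frac{\rho_0'}{\rho_0^2}\xi^2\Big)dr-\frac{y(r_1)^2}{\rho_0(r_1)}.$$
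Here $-V(2r+V)\rho_0'\geq0$, and the last term in \eqref{form} is also nonnegative. Setting $\sigma=w^2/\rho_0$, we obtain
\begin{equation}\label{outineq}
\Q_k^{out}(y)\geq\int_{r_1}^1\sigma\big(r^3\xi'^2+(k^2-1)r\xi^2\big)dr-\frac32y(r_1)^2.
\end{equation}
Since $|V'/V|\le C/d$, this inequality extends by density to the whole form domain. Statement 1 follows.

The function $\sigma$ is nonincreasing. So if $\xi(r_1)=0$, the Cauchy--Schwarz inequality gives $\sigma(r)\xi(r)^2\le\frac14\int_{r_1}^1\sigma\xi'^2$, and hence $\int_{r_1}^1\sigma r\xi^2\le\frac1{16}\int_{r_1}^1\sigma\xi'^2$. Since $r^3\geq\frac{27}{64}$, statement 2 follows from \eqref{outineq}.

Finally, let $y=rw\xi$ with $\xi\in C_c^\infty((0,1))$. As $M,\ep\to0$, the coefficients of $\Q_0$ converge uniformly on the support of $\xi$, and the same computation shows that
$$\Q_0(y)\to\int_0^1w^2(r^3\xi'^2-r\xi^2)\,dr.$$
Take $\xi$ supported in $[\delta,1-\delta]$, equal to $1$ on $[2\delta,1-2\delta]$, and with $|\xi'|\le C/\delta$. The positive part of the integral is $O(\delta^2)$, so the integral is negative for small $\delta$. This defines $y_*$.
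\end{proof}

\subsubsection{The kernel and the index}\label{subsecindex}

Let
$$E_k(y)=\int_0^{r_1}\Big(y'^2+\frac{k^2}{r^2}y^2\Big)r\,dr.$$
For $r\le r_1$ we have $y(r)^2\le E_k(y)/k$ if $k\geq1$, and $y(r)^2\le\log(r_1/r)E_0(y)$ if $y(r_1)=0$.

\begin{lemma}\label{emptylemma}
For the empty ring and small $M$, $\LL:X\to Y$ is an isomorphism.
\end{lemma}

\begin{proof}
On $[0,r_1]$ we have $q_0=0$ and $\rho_0\le1$, so $\Q_k^{in}\geq E_k$. For $k\geq2$ we have $E_k\geq2y(r_1)^2$, and Lemma \ref{outer} shows that $\Q_k$ is positive definite. The form $\Q_0$ is negative at $y_*$ and positive definite on $\{y(r_1)=0\}$. Hence $\Q$ has trivial kernel, and we apply Lemma \ref{weighted}.
\end{proof}

\begin{lemma}\label{index}
Consider the ring with a core. We can fix $a$ and $\ep$ so that, for all small $M$:
\begin{enumerate}
\item For every $\nu\in[\nu_-,\nu_+]$, the kernel of $\Q$ contains only functions of the form $y(r)\cos m\theta$.
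\item For $\nu=\nu_\pm$ the kernel is trivial. The index is $2$ at $\nu_-$ and $3$ at $\nu_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compare $\Q_k^{in}$ with the form of the circular patch. Let $\omega_0=(rU)'/r$ be the vorticity of the radial flow. On $[0,r_1]$ we have $\rho_0=1+O(M^2)$ and $\rho_0'=O(M^2r)$, and $|V|/r$ is bounded below on the support of $\omega_0$. Hence, for fixed $a$ and $\ep$,
$$q_0'/V=\omega_0'/V+O(M^2)\quad\text{uniformly on }[0,r_1].$$
On $[0,r_1]$, the function $\omega_0'/V$ is supported in the layer $|r-\ep|\le a\ep$ and in $[\frac14,\frac12]$. On the second set it is $O(\ep^2)$. In the layer, $\omega_0$ decreases from $2\mu$ to $0$ and $V/r=\mu-1+O(a)$. Thus $-(\omega_0'/V)\,r\,dr$ is a positive measure there, of mass
$$\frac{2\mu}{\mu-1}+O(a)=2\nu+O(a).$$
Moreover, $|y(r)-y(\ep)|^2\le CaE_k(y)$ in the layer, and the last integrand in \eqref{form} is $O(M^2)(y^2+y'^2)$. We conclude that, if $k\geq1$ or $y(r_1)=0$,
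\begin{equation}\label{inner}
\big|\Q_k^{in}(y)-E_k(y)+2\nu y(\ep)^2\big|\le\vartheta\big(E_k(y)+y(\ep)^2\big),\qquad\vartheta=C(\sqrt a+\ep^2)+C_{a,\ep}M^2.
\end{equation}
The constants do not depend on $k$ or $\nu$. Below we only need $\ep$ and $\vartheta$ to be small in terms of $m$.

\emph{The mode $k=0$.} By \eqref{inner} and Lemma \ref{outer}, $\Q_0$ is positive definite on $\{y(\ep)=y(r_1)=0\}$. The function $y_0=\min\{1,(1-\log(r/\ep))_+\}$ satisfies $E_0(y_0)=y_0(\ep)=1$, so that $\Q_0(y_0)\le1-2\nu+2\vartheta<0$. The supports of $y_0$ and $y_*$ are disjoint. Hence $\Q_0$ has index $2$ and trivial kernel for every $\nu$.

\emph{The modes $k\geq\nu+\frac12$.} By \eqref{inner} and Lemma \ref{outer}, for every $k\geq2$,
\begin{equation}\label{lower}
\Q_k(y)\geq(1-2\vartheta)E_k(y)-2\nu y(\ep)^2-\tfrac32y(r_1)^2,
\end{equation}
with strict inequality unless $y=0$ on $[r_1,1)$. In the variable $t=\log r$ we have $E_k=\int(y_t^2+k^2y^2)\,dt$. On an interval of length $l$, this integral is at least $k\tanh(kl)$ times the value of $y^2$ at either endpoint. Splitting $(0,r_1)$ at $\ep$ and at $\sqrt{\ep r_1}$, we get
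$$E_k(y)\geq k\tanh(l)\big(2y(\ep)^2+y(r_1)^2\big),\qquad l=\tfrac12\log(r_1/\ep).$$
Since $\nu\geq\frac32$, the right side of \eqref{lower} is at least $\big(1-2\vartheta-\frac\nu{k\tanh l}\big)E_k(y)$. If $k\geq\nu+\frac12$, then $\frac\nu k\le\frac{2m+1}{2m+2}$, and so $\Q_k$ is positive definite. This covers $k\geq2m$ for every $\nu$, and $k=m$ for $\nu=\nu_-$.

\emph{The mode $k=m$ at $\nu=\nu_+$.} By \eqref{lower} and $E_m\geq2y(r_1)^2$, the form $\Q_m$ is positive definite on $\{y(\ep)=0\}$. The function
$$y_m=\big(\min\{r/\ep,\ep/r\}^m-(\ep/r_1)^m\big)_+$$
vanishes for $r\geq r_1$ and satisfies $E_m(y_m)\le2m$ and $y_m(\ep)=1-O(\ep^m)$. Since $2\nu_+=2m+1$, \eqref{inner} gives $\Q_m(y_m)<0$. Hence $\Q_m$ has index $1$ and trivial kernel.
\end{proof}

\subsection{Step 4. The bifurcation}

We fix $a$ and $\ep$ as in Lemma \ref{index}, take $M$ small, and write $\F_\nu(\phi)=\F[\phi,0,0]$ and $\LL_\nu=\LL$. Choose $K>0$ such that $W+K\geq1$ for all $\nu$. By Lemma \ref{weighted}, $\LL_\nu-K:X\to Y$ is an isomorphism.

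By Lemma \ref{C1} and the inverse function theorem, the map $\phi\mapsto\F_\nu(\phi)-K\phi$ has a local inverse $\mathcal G_\nu$. It is defined on a ball of $Y$ independent of $\nu$, and both $\mathcal G_\nu$ and its derivative are jointly continuous. On a small ball of $X$ we set
$$\mathcal T(\nu,\phi)=\mathcal G_\nu(-K\phi).$$
The fixed points of $\mathcal T(\nu,\cdot)$ are zeros of $\F_\nu$. The map $\mathcal T$ is compact because the inclusion $X\subset Y$ is, and it satisfies hypothesis 1 of Theorem \ref{kras}.

The operator $\pa_\phi\mathcal T(\nu,0)=K(K-\LL_\nu)^{-1}$ is symmetric for the $L^2$ product, so its algebraic and geometric multiplicities agree. The eigenfunctions of $-\LL_\nu$ in $\HH$ belong to $X$, by Lemma \ref{weighted} applied to $W$ minus a constant. Therefore the eigenvalues of $\pa_\phi\mathcal T(\nu,0)$ are the numbers $K/(K+\lambda)$, where $\lambda>-K$ is an eigenvalue of $-\LL_\nu$. Such a number exceeds $1$ exactly when $\lambda<0$, and equals $1$ exactly when $\lambda=0$. Hypotheses 2 and 3 now follow from Lemma \ref{index}.

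Theorem \ref{kras} provides fixed points $\phi_j\neq0$, with $\phi_j\to0$ in $X$ and parameters $\nu_j\to\nu$. We have
$$\phi_j=\pa_\phi\mathcal T(\nu,0)\phi_j+o(\|\phi_j\|_X).$$
By compactness, a subsequence of $\phi_j/\|\phi_j\|_X$ converges to a nonzero element of the kernel of $\LL_\nu$. By Lemma \ref{index}, this element is of the form $y(r)\cos m\theta$. So for large $j$ in the subsequence, the rotations that preserve $\psi_0+\phi_j$ are exactly those by multiples of $2\pi/m$.

Lemma \ref{smooth} gives smooth solutions $(\rho_j,u_j)$ of \eqref{eulerM} of the form \eqref{rota}, equal to $(1,0)$ for $r\geq2$. Since $\rho_j(u_j-x^\perp)=\nabla^\perp(\psi_0+\phi_j)$ in $\DD$, their least period is $2\pi/m$. By the same lemma, we can choose $j$ so large that the profile $(\rho_j,u_j)$ is at distance less than $M$ from its radial flow in $C^{\lfloor1/M\rfloor}(\RR^2)$.

Finally we take $M=\Omega$. Then $(\rho_j,Mu_j)(x,Mt)$ solves \eqref{euler} and has properties 1 and 2. Property 3 holds because $a$ and $\ep$ are fixed, so that $\rho_0-1=O(M^2)$ and $MUe_\theta=O(M)$ in every $C^k$, uniformly in $\nu$. This proves Theorem \ref{mainthm}. \qed

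\section{Desingularization of V-states and proof of Theorem \ref{vstatethm}}\label{secvstates}

In this section the radial flow is the empty ring, with a fixed Mach number $M_0$ for which Lemma \ref{emptylemma} holds. We will place a copy of the V-state of size $\ep$ at its center. For $r\le r_1$ the density $\rho_0$ is a constant $\rho_*$, and $\psi_0=\psi_0(0)-\rho_*r^2/2$.

\subsection{Step 1. Rescaling equation \eqref{F}}

By Lemmas \ref{C1} and \ref{emptylemma} and the implicit function theorem, for small $(b,g)$ equation \eqref{F} has a unique small solution $\phi\in X$. It depends continuously on $(b,g)$ and satisfies $\|\phi\|_X\le C(\|b\|_{L^\infty}+\|g\|_{L^4})$.

Let $K\geq1$, and let $\tilde b$ and $\tilde g$ be symmetric functions bounded by $K$ and supported in $\DD_K$. For small $\ep$ we take
\begin{equation}\label{bg}
b(x)=\ep^2\,\tilde b(x/\ep),\qquad g(x)=\rho_*^{-1}\,\tilde g(x/\ep).
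\end{equation}
Then $\|\phi\|_X\le C\ep^{1/2}$. In particular, $\B(\psi)=B_0(0)$ and $\B'(\psi)=0$ in $\DD_{1/2}$. We define
\begin{equation}\label{psitilde}
\tilde\psi(y)=\frac{\psi(\ep y)-\psi(0)}{\rho_*\ep^2}+N*\tilde g(0).
\end{equation}

\begin{lemma}\label{limit}
As $\ep\to0$, $\tilde\psi-\big(N*\tilde g-\frac12|y|^2\big)\to0$ in $C^1_{loc}(\RR^2)$, uniformly in $\tilde b$ and $\tilde g$.
\end{lemma}

\begin{proof}
It suffices to prove the convergence along a subsequence of any sequence $(\ep_j,\tilde b_j,\tilde g_j)$ with $\ep_j\to0$. We may assume that $\tilde g_j\rightharpoonup\tilde g$ in $L^4$, so that $N*\tilde g_j\to N*\tilde g$ in $C^1_{loc}$. Let
$$\tilde\phi_j(y)=\frac{\phi_j(\ep_jy)-\phi_j(0)}{\rho_*\ep_j^2}.$$
On bounded sets we have $\tilde\psi_j=\tilde\phi_j-\frac12|y|^2+N*\tilde g_j(0)$. Clearly $\tilde\phi_j(0)=0$, and $\nabla\tilde\phi_j(0)=0$ by symmetry. Moreover,
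$$\|\nabla^2\tilde\phi_j\|_{L^4(\DD_{1/\ep_j})}=\rho_*^{-1}\ep_j^{-1/2}\|\nabla^2\phi_j\|_{L^4(\DD)}\le C.$$
Hence a subsequence converges in $C^1_{loc}$ to a symmetric function $\tilde\phi$ with $\nabla^2\tilde\phi\in L^4(\RR^2)$.

At the points $x=\ep_jy$ with $y$ bounded, we have $q=g_j$, while $\nabla\psi_j\to0$ and $\rho\to\rho_*$ uniformly. Thus \eqref{P} gives $\Delta\tilde\phi_j-\tilde g_j\to0$ in $L^4_{loc}$. It follows that $\tilde\phi-N*\tilde g$ is harmonic, with Hessian in $L^4(\RR^2)$. It is therefore affine, and by symmetry it is constant. Its value at the origin is $-N*\tilde g(0)$, which proves the lemma.
\end{proof}

\subsection{Step 2. The equation for the level sets}

Let $(D,\gamma)$ be regular and let $\kappa_0=\Psi|_{\pa D}$. Since $\Delta\Psi=\gamma-2>0$ in $D$, the maximum principle and Hopf's lemma give $\Psi<\kappa_0$ in $D$ and $\pa_n\Psi>0$ on $\pa D$. We fix $t_0>0$ such that $(y,t)\mapsto y+tn(y)$ is an embedding of $\pa D\times[-t_0,t_0]$, on which $\pa_t[\Psi(y+tn)]>0$. For $\eta\in C(\pa D)$ with $|\eta|\le t_0$, let $D_\eta$ be the region enclosed by the curve $y+\eta(y)n(y)$. We set $D^+=D_{t_0}$.

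If $f$ is close to $\Psi$ in $C^1(\overline{D^+})$ and $\kappa$ is close to $\kappa_0$, then $f>\kappa$ on $\pa D^+$, and
\begin{equation}\label{H}
\{y\in D^+:f(y)<\kappa\}=D_{H[f,\kappa]}
\end{equation}
for a unique function $H[f,\kappa]$ on $\pa D$. This function is $C^1$ in $(y,\kappa)$, with uniform bounds. It is Lipschitz in $f$ for the uniform norms, and $H[\Psi,\kappa_0]=0$.

As in \cite{CCG}, the unknown is a family of level curves indexed by $s\in[-1,1]$. Let $\mathcal C$ be the space of continuous symmetric functions on $\pa D\times[-1,1]$, and for $\eta\in\mathcal C$ let $\bar\eta=-\int_{-1}^1\eta(\cdot,s)F'(s)\,ds$. For small $z=(\eta,\gamma_1,\kappa_1)\in\mathcal C\times\RR^2$ we define
\begin{equation}\label{cake}
\tilde g[z]=-(\gamma+\gamma_1)\int_{-1}^11_{D_{\eta(\cdot,s)}}F'(s)\,ds,\qquad\Psi_z=N*\tilde g[z]-\tfrac12|y|^2.
\end{equation}
The map $z\mapsto\tilde g[z]$ is continuous into $L^4$, so $\Psi_z\to\Psi$ in $C^1(\overline{D^+})$ as $z\to0$.

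Fix $K>(\gamma+1)(\|\Psi-\kappa_0\|_{L^\infty(D^+)}+3)$ such that $\overline{D^+}\subset\DD_K$. Let $\tilde b\in C(\overline{D^+})$ be symmetric with $|\tilde b|\le K$, extended by zero. Let $\tilde\psi$ be the function \eqref{psitilde} associated with $\tilde b$ and $\tilde g[z]$. We want to solve
\begin{equation}\label{system}
\begin{aligned}
\eta(\cdot,s)&=\Lambda_\ep(z,\tilde b)(\cdot,s)\equiv H[\tilde\psi,\kappa_0+\kappa_1+\ep s],\\
\tilde b&=\Theta_\ep(z,\tilde b)\equiv-(\gamma+\gamma_1)\int_{\tilde\psi-\kappa_0-\kappa_1}^\infty F(s/\ep)\,ds\quad\text{in }\overline{D^+}.
\end{aligned}
\end{equation}
By Lemma \ref{limit}, for small $z$ and $\ep$ the maps $\Lambda_\ep$ and $\Theta_\ep$ are well defined and continuous, their ranges are bounded in $C^1$, and $|\Theta_\ep|\le K$. In addition,
\begin{equation}\label{Lambdalimit}
\Lambda_\ep(z,\tilde b)\to\Lambda_0(z)\equiv H[\Psi_z,\kappa_0+\kappa_1]\quad\text{in }\mathcal C\text{ as }\ep\to0,\text{ uniformly in }(z,\tilde b).
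\end{equation}

\begin{lemma}\label{patchlinear}
We have $\Lambda_0(z)=\Lambda'z+o(\|z\|)$, where $\Lambda'$ is the compact operator
$$\Lambda'z=-\frac{\gamma S\bar\eta+\gamma_1N*1_D-\kappa_1}{\pa_n\Psi}.$$
The operator $Jz=\eta-\Lambda'z$ maps $\mathcal C\times\RR^2$ onto $\mathcal C$ and has a finite dimensional kernel.
\end{lemma}

\begin{proof}
In the coordinates $y'+tn(y')$, the area element is $(1+O(t))\,dt\,d\ell$. Since the singularity of $N$ is logarithmic,
$$\sup_{y\in\pa D}\int_{\pa D}\big|N(y-y'-tn(y'))-N(y-y')\big|\,d\ell(y')\to0\quad\text{as }t\to0.$$
Hence $\Psi_z=\kappa_0+\gamma S\bar\eta+\gamma_1N*1_D+o(\|z\|)$ uniformly on $\pa D$. On the other hand, the mean value theorem along the normals gives $\kappa_0+\kappa_1-\Psi_z=(\pa_n\Psi+o(1))\Lambda_0(z)$ on $\pa D$. This proves the expansion. The operator $\Lambda'$ is compact because $S$ is, and so $J$ has a finite dimensional kernel.

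On continuous symmetric functions, $L$ is Fredholm of index zero. It is also symmetric for the product of $L^2(d\ell)$, so its range is the orthogonal complement of its kernel. By \eqref{regular}, this range and the functions $1$ and $|y|^2$ together span the whole space. Note that $\gamma N*1_D=\kappa_0+\frac12|y|^2$ on $\pa D$. Given $f\in\mathcal C$, we can therefore solve
$$L\eta_0+\gamma_1N*1_D-\kappa_1=\pa_n\Psi\,\bar f.$$
Then $z=(\eta_0+f-\bar f,\gamma_1,\kappa_1)$ satisfies $Jz=f$.
\end{proof}

\subsection{Step 3. The fixed point}

We restrict $J$ to a closed complement $\mathcal Z$ of its kernel, on which it is invertible. For $z\in\mathcal Z$, the system \eqref{system} says that $(z,\tilde b)$ is a fixed point of the continuous compact map
$$(z,\tilde b)\mapsto\Big(J^{-1}\big(\Lambda_\ep(z,\tilde b)-\Lambda'z\big),\ \Theta_\ep(z,\tilde b)\Big).$$
By Lemma \ref{patchlinear} and \eqref{Lambdalimit}, for every small $\delta>0$ and every $\ep<\ep(\delta)$ this map sends the convex set $\{\|z\|\le\delta,\ |\tilde b|\le K\}$ into itself. Schauder's theorem then gives a solution of \eqref{system} for every small $\ep$, and we can choose it so that $z\to0$ as $\ep\to0$.

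For this solution, \eqref{H} and \eqref{cake} give
$$\tilde g=(\gamma+\gamma_1)\,F\Big(\frac{\tilde\psi-\kappa_0-\kappa_1}{\ep}\Big)\quad\text{in }D^+.$$
Thus in $D^+$, $\tilde b$ is a smooth function of $\tilde\psi$ whose derivative is $\tilde g$, and both $\tilde b$ and $\tilde g$ vanish near $\pa D^+$. By \eqref{bg} and \eqref{psitilde}, the hypothesis of Lemma \ref{smooth} holds. We obtain a smooth rotating solution $(\rho,u)$ of \eqref{eulerM} with Mach number $M_0$.

The rescaled profile $(\rho(\ep y),\ep^{-1}u(\ep y))$ gives a solution of the form \eqref{rota} with Mach number $M=\ep M_0$, which is at rest for $|y|\geq2M_0/M$. On bounded sets we have $\rho(\ep y)\to\rho_*$ uniformly, and
$$\ep^{-1}u(\ep y)=y^\perp+\frac{\rho_*}{\rho(\ep y)}\nabla^\perp\tilde\psi(y),\qquad(\curl u)(\ep y)=\frac{\rho(\ep y)}{\rho_*}\,\tilde g(y).$$
The convergence stated in Theorem \ref{vstatethm} follows from Lemma \ref{limit} and $z\to0$.

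Finally, every Kirchhoff ellipse is a limit of regular ones by Lemma \ref{ellipses}, and neither $M_0$ nor $\rho_*$ depends on the V-state. A diagonal argument covers the remaining ellipses. \qed

\section*{}
\vspace{-1cm}
\appendix

\section{Basic integrals and regular V-states}\label{appintegrals}

We identify $\RR^2$ with $\mathbb C$. Let $y(\theta)=e^{i\theta}+Qe^{-i\theta}$, with $0\le Q<1$. Then
$$|y(\theta)-y(\theta')|=|1-e^{i(\theta-\theta')}|\,|1-Qe^{i(\theta+\theta')}|.$$
The Fourier series of the logarithm gives the formula
\begin{equation}\label{integral}
\frac1{2\pi}\int_{-\pi}^\pi\log|y(\theta)-y(\theta')|\cos k\theta'\,d\theta'=-\frac{1+Q^k}{2k}\cos k\theta,\qquad k\geq1,
\end{equation}
which underlies Love's stability analysis of the ellipse \cite{Lo}.

\begin{lemma}\label{ellipses}
The Kirchhoff ellipses are regular, with $m=2$, for all but countably many aspect ratios.
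\end{lemma}

\begin{proof}
Condition \eqref{regular} is invariant under dilations, so we may parametrize $\pa D$ by $y(\theta)$. Kirchhoff's solution has $\gamma=4/(1-Q^2)$ and, up to a constant,
$$\Psi=\frac12\Big(\frac{1-Q}{1+Q}\,y_1^2+\frac{1+Q}{1-Q}\,y_2^2\Big)\quad\text{in }D.$$
Hence $\pa_n\Psi=|y'(\theta)|$. A symmetric $\eta$ with zero integral can be written as $\eta\,|y'|=\sum_{k\geq1}\eta_k\cos k\theta$. By \eqref{integral},
$$L\eta=\sum_{k\geq1}\Big(1-\frac{2(1+Q^k)}{k(1-Q^2)}\Big)\eta_k\cos k\theta.$$
Each multiplier is strictly decreasing in $Q$, so it vanishes at most once.
\end{proof}

By \cite{Bu,HMV}, for each $m\geq2$ there is a curve of V-states $(D^\sigma,\gamma_\sigma)$, defined for small $|\sigma|$, with $\gamma_\sigma\to\frac{2m}{m-1}$ as $\sigma\to0$. Their boundaries are smooth and have symmetric parametrizations $e^{i\theta}+\sigma e^{-i(m-1)\theta}+o(\sigma)$, where the error is measured in $C^1$.

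\begin{lemma}
These V-states are regular for all small $\sigma\neq0$.
\end{lemma}

\begin{proof}
In the variable $\theta$, the operators $L_\sigma$ converge in norm on $C(\T)$ to the operator $L_0$ of the unit disk with $\gamma=\frac{2m}{m-1}$. By \eqref{integral} with $Q=0$,
$$L_01=\frac1{m-1},\qquad L_0\cos k\theta=\frac{1}{m-1}\Big(1-\frac mk\Big)\cos k\theta.$$
Suppose that $\eta_j$ solves \eqref{regular} for $\sigma=\sigma_j\to0$, with $\sigma_j\neq0$ and $\|\eta_j\|_\infty=1$. Then $L_0\eta_j\to0$. Since $L_0$ is Fredholm, a subsequence of $\eta_j$ converges uniformly to $\pm\cos m\theta$. On the boundary, $|y|^2-1=2\sigma_j\cos m\theta+o(\sigma_j)$. Therefore
$$0=\int(|y|^2-1)\eta_j\,d\ell=\pm2\pi\sigma_j+o(\sigma_j),$$
which is a contradiction.
\end{proof}

\section{Estimates on $\LL$}\label{appestimates}

In this appendix $\LL=\dv(A\nabla\,\cdot\,)-W$ is an operator that commutes with rotations and reflections. The matrix $A=A^{T}$ is smooth and positive definite on $\overline\DD$, the function $W$ is smooth in $\DD$, and $d^4W$ has a positive limit at $r=1$. As before, all spaces consist of symmetric functions.

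\begin{lemma}\label{weighted}
The following statements hold:
\begin{enumerate}
\item If $\phi\in\HH$ and $\LL\phi\in C_c^\infty(\DD)$, then $\phi\in X$.
\item If $\LL$ is injective on $\HH$, then $\LL:X\to Y$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
We cover $\DD$ by disks of center $x$ and radius $d(x)^2/4$ whose doubles have bounded overlap. On each of them we apply the rescaled interior $W^{2,4}$ estimate \cite[Theorem 9.11]{GT}, using $|W|\le Cd^{-4}$. Adding the fourth powers with the weight $\varpi^{-4}$, we get
\begin{equation}\label{local}
\|\phi\|_X\le C\big(\|\LL\phi\|_Y+\|d^{-4}\phi\|_Y\big)\qquad\text{for }\phi\in W^{2,4}_{loc}(\DD).
\end{equation}

Let $\phi$ be as in statement 1. It is smooth in $\DD$. We can choose $d_0,\sigma>0$ so small that, for $d\le d_0$, we have $\LL\phi=0$, $W>0$ and
$$|\dv(A\nabla e^{-\sigma/d})|\le C(\sigma^2d^{-4}+\sigma d^{-3})e^{-\sigma/d}\le We^{-\sigma/d}.$$
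Take $C_0$ such that $|\phi|<C_0e^{-\sigma/d}$ on the circle $d=d_0$. The functions $(\pm\phi-C_0e^{-\sigma/d})_+$, restricted to $\{d<d_0\}$ and extended by zero, belong to $\HH$. Using them as test functions in the inequality $\LL(\pm\phi-C_0e^{-\sigma/d})\geq0$, we see that they vanish. Thus
\begin{equation}\label{decay}
|\phi|\le C_0e^{-\sigma/d}\quad\text{for }d\le d_0.
\end{equation}
Hence $d^{-4}\phi\in Y$, and statement 1 follows from \eqref{local}.

For statement 2, the operator $\LL:X\to Y$ is bounded, and it is injective because $X\subset\HH$. Let $f\in C_c^\infty(\DD)$. The form of $-\LL$ becomes coercive on $\HH$ after adding a multiple of $\|\phi\|_{L^2}^2$. So the Fredholm alternative gives $\phi\in\HH$ with $\LL\phi=f$ and
$$\|\phi\|_{L^4}\le C\|\phi\|_\HH\le C\|f\|_{L^2}\le C\|f\|_Y.$$
By statement 1, $\phi\in X$. We multiply the equation by $\zeta^4\phi^3$, where $\zeta=d^{-3}\varpi^{-1}$, and integrate by parts. This is justified by \eqref{decay} and \eqref{sobolev}. After absorbing the mixed term into $3\int\zeta^4\phi^2A\nabla\phi\cdot\nabla\phi$, we obtain
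$$\int_\DD\big(W-C|\nabla\log\zeta|^2\big)\zeta^4\phi^4\,dx\le\int_\DD|f|\,\zeta^4|\phi|^3\,dx.$$
Since $|\nabla\log\zeta|^2\le Cd^{-3}$, the bracket is bounded below by a positive multiple of $d^{-4}$ outside a compact subset of $\DD$. By H\"older's inequality,
$$\|d^{-4}\phi\|_Y^4\le C\|f\|_Y\|d^{-4}\phi\|_Y^3+C\|\phi\|_{L^4}^4.$$
Together with \eqref{local}, this gives $\|\phi\|_X\le C\|f\|_Y$. Since $C_c^\infty(\DD)$ is dense in $Y$, the operator $\LL$ is onto.
\end{proof}

\end{document}
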